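\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qal}{\overline{\mathbb{Q}}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\hh}{\widehat{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\en}{End}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Integral points on covers of abelian varieties]{Integral points on ramified covers of abelian varieties and the Mordell--Lang problem for additive extensions}
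\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi:X\to A$ be a generically finite morphism from a projective variety onto an abelian variety over a number field, and let $B$ be an effective divisor on $X$. In 1991, Faltings proved that $X\setminus B$ has finitely many integral points if $X=A$ and $B$ is ample. We prove, for arbitrary $X$, that the integral points are not Zariski dense as soon as $\pi_*B$ is ample. No positivity is required of $B$ itself, and this gives new cases of the Lang--Vojta conjecture. As a consequence we answer a question of Ghioca, Hu, Scanlon and Zannier: in characteristic zero, the Mordell--Lang statement for finitely generated groups holds in every extension of an abelian variety by $\Ga$.
Both results rest on an asymptotic formula for heights: at generic points of $X$ lying over a group of finite rank, the height attached to any divisor $D$ is determined by $\pi_*D$ to first order.
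\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be an abelian variety of positive dimension, let $X$ be a geometrically irreducible projective variety and let $\pi:X\to A$ be a surjective, generically finite morphism, all defined over a number field $K$. We call $X$ a \emph{cover} of $A$. Let $B$ be an effective Cartier divisor on $X$, with local Weil functions $\lambda_{B,v}$, and let $S$ be a finite set of places of $K$ containing the archimedean ones.

A subset of $(X\setminus B)(K)$ is \emph{$S$-integral} if there are constants $c_v$, almost all zero, such that $\lambda_{B,v}\leq c_v$ on it for every $v\notin S$. For example, the $\mathcal{O}_{K,S}$-points of any model of $X\setminus B$ of finite type form such a set.

Faltings \cite{Fal91} proved Lang's conjecture that $S$-integral sets are finite when $X=A$ and $B$ is ample. His argument has two halves. An approximation theorem shows that the height $h_B$ of an integral point is negligible compared with its N\'eron--Tate height, and the ampleness of $B$ shows that it is not. On a cover the first half is unchanged, so integral points are not Zariski dense when $B$ is big. However, if $B$ is only one of the sheets of $X$ over an ample divisor of $A$, then $B$ need not be big, and the second half breaks down.

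The Lang--Vojta conjecture predicts that integral points on a variety of log general type are never Zariski dense. By Kawamata's structure theorem \cite{Kaw81}, $X\setminus B$ is of log general type whenever $\pi_*B$ is ample. We prove the conjecture for these varieties.

\begin{theorem}\label{thm:main}
Let $\pi:X\to A$ and $B$ be as above, and assume that $\pi_*B$ is ample. Then no $S$-integral subset of $(X\setminus B)(K)$ is Zariski dense in $X$.

In particular, if $A$ is geometrically simple, $\pi$ is finite and $B\neq0$, then every $S$-integral subset of $(X\setminus B)(K)$ is finite.
\end{theorem}

Other general results on integral points require a semiabelian variety in which the points lie on a proper subvariety or avoid a divisor \cite{Fal94,Voj96,Voj99}, or else positive divisors supported on the boundary, to which the Subspace Theorem is applied \cite{CZ04,Lev09,RV20}. For ramified covers of abelian varieties, a Hilbert irreducibility theorem is proved in \cite{CDJLZ22}, but it does not give degeneracy. Degeneracy is known for entire curves \cite{NWY07,CDY22} and, in many cases, over function fields \cite{XY23}. To our knowledge, Theorem \ref{thm:main} was open already in the following case.

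\begin{example}
Let $A$ be the Jacobian of a curve of genus $2$, with theta divisor $\Theta=\mathrm{div}(s_1)$, and let $s_2,s_3$ be general sections of $2\Theta$ and $3\Theta$. The equation $w^2=s_2^2+s_1s_3$ defines a smooth double cover $X$ of $A$. We have $\pi^*\Theta=B+B'$, where $B$ and $B'$ are given by $s_1=0$, $w=\pm s_2$. Then $\pi_*B=\Theta$ is ample. On the other hand $B\cdot\pi^*\Theta=2$ and $B\cdot B'=4$, so the boundary is a single curve with $B^2=-2$.
\end{example}

We apply Theorem \ref{thm:main} to the Mordell--Lang problem. Let $G$ be a connected commutative algebraic group over an algebraically closed field $\Omega$ of characteristic zero. We say that $G$ has the \emph{Mordell--Lang property} if, for every closed subvariety $V\subseteq G$ and every finitely generated subgroup $\Gamma\subseteq G(\Omega)$, the set $V\cap\Gamma$ is a finite union of cosets of subgroups of $\Gamma$.

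Semiabelian varieties have this property \cite{Fal94,Voj96,McQ95}. Groups containing $\Ga^2$ or $\Ga\times\Gm$ do not: intersect a parabola with $\Z^2$, or the diagonal with $\Z\times2^{\Z}$. This leaves the extensions of abelian varieties by $\Ga$, and Ghioca, Hu, Scanlon and Zannier \cite{GHSZ19} asked whether they have the property. They proved it for split extensions under the Bombieri--Lang conjecture, and unconditionally in special cases, such as extensions of elliptic curves over $\Qal$. We answer their question in general.

\begin{theorem}\label{thm:ML}
Every extension of an abelian variety by $\Ga$ over $\Omega$ has the Mordell--Lang property. Hence a connected commutative algebraic group over $\Omega$ has this property if and only if its maximal connected affine subgroup is a torus or $\Ga$.
\end{theorem}

Additive extensions lie outside the scope of the Zilber--Pink conjecture for mixed Shimura varieties, for which proofs have recently been announced (see the introduction of \cite{DO26}).

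\begin{remark}
In Theorem \ref{thm:ML} one cannot allow groups of finite rank. If $E/\Q$ is an elliptic curve of positive rank, the graph of the $x$-coordinate in $E\times\Ga$ contains infinitely many points of $E(\Q)\times\Q$. Theorem \ref{thm:main} needs some hypothesis on $B$, as the case $X=A$, $B=0$ shows. It says nothing about the density of all rational points of $X$. Neither theorem is effective.
\end{remark}

The missing half of Faltings's argument is supplied by the following result. We write $\hh$ for the N\'eron--Tate height of an ample symmetric line bundle on $A$.

\begin{theorem}\label{thm:height}
Let $\pi:X\to A$ be a cover over $\Qal$, let $D$ be a Cartier divisor on $X$, let $\Gamma\subseteq A(\Qal)$ be a subgroup of finite rank and let $\eps>0$. There are a proper closed subset $Z\subsetneq X$ and a constant $c$ such that
$$\left|h_D(x)-\frac{h_{\pi_*D}(\pi(x))}{\deg\pi}\right|\leq\eps\,\hh(\pi(x))+c$$
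for all $x\in(X\setminus Z)(\Qal)$ with $\pi(x)\in\Gamma$.
\end{theorem}

For an exceptional divisor of a blow-up, inequalities of this kind were deduced from Vojta's conjecture by Silverman \cite{Sil05}. The case we need is different: $\deg\pi>1$, the divisor is not contracted, and we want a lower bound.

The proof of Theorem \ref{thm:height} uses Vojta's method \cite{Voj91}, as developed by Faltings \cite{Fal91} and Bombieri \cite{Bom90}. In Section \ref{sec:red} we reduce to showing that $h_D$ cannot be very negative along a generic sequence if $\pi_*D$ is ample. We then pick $m$ terms of the sequence and add a weighted sum of copies of $D$ to the usual Vojta bundle on $X^m$.

The main point, proved in Section \ref{sec:est}, is that the resulting bundle is big on the relevant subvarieties for large $m$, although $D$ need not even be pseudo-effective. In the directions where the Vojta bundle degenerates, the curvature is a sum of $m$ independent values of the curvature of $D$. By the law of large numbers, this sum is usually close to a positive multiple of the class of $\pi_*D$. The holomorphic Morse inequalities then produce sections. The probabilistic evaluation of Morse integrals is an idea of Demailly \cite{Dem11}, who used it for jet differentials. The law of large numbers plays a different role in \cite{FW94}.

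In Sections \ref{sec:ineq} and \ref{sec:arith} we find a section of small height and estimate its order of vanishing at the chosen point. In Section \ref{sec:proof} the product theorem gives a contradiction. Theorems \ref{thm:main} and \ref{thm:ML} are deduced in Section \ref{sec:appl}.

\subsubsection*{Notation}
Line bundles are written additively. A sequence of points of an irreducible variety is \emph{generic} if each proper closed subset contains only finitely many of its terms. The notation $f\ll g$ means $f\leq cg$ for a constant $c>0$ depending only on the data fixed at that stage.

\section{Preliminaries}

\subsection{Heights and adelic line bundles}
We refer to \cite{BG06} for heights. Sums $\sum_v$ run over the places of a number field $K$ over which the data are defined. The absolute value $|\cdot|_v$ extends a standard one on $\Q$, and $n_v=[K_v:\Q_v]/[K:\Q]$. The height $h(f)$ of a non-zero polynomial is the absolute logarithmic height of its coefficients, seen as a projective point.

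For an abelian variety $A/\Qal$ we put $A_\R=A(\Qal)\otimes\R$. This space has the Euclidean norm $|y|=\hh(y)^{1/2}$, and homomorphisms induce continuous linear maps. For $\xi\in A_\R$, let $A_\xi$ be the smallest abelian subvariety with $\xi\in(A_\xi)_\R$. A homomorphism kills $\xi$ if and only if it kills $A_\xi$.

We use adelic line bundles in the sense of Zhang \cite{Zha95}, with intersection numbers normalized by $[K:\Q]$. Only two basic examples occur. One is $\mathcal{O}(1)$ on $\PP^r$, with the \emph{standard metric} $\|z_j\|_v=|z_j|_v/\max_l|z_l|_v$. The other is an ample symmetric rigidified line bundle $L$ on $A$ with its canonical metric. Both are nef, and so are their pull-backs and sums. Intersection numbers of nef adelic line bundles are non-negative. For the canonical metric there are isometries
\begin{equation}\label{eq:cube}
(bp_1+b'p_2)^*\ov L+(bp_1-b'p_2)^*\ov L\cong2b^2p_1^*\ov L+2b'^2p_2^*\ov L\qquad(b,b'\in\Z)
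\end{equation}
on $A\times A$, where $p_1,p_2$ are the projections.

For a non-zero section $s$ of an adelic line bundle we put $h(s)=\sum_vn_v\log\sup\|s\|_v$. As in \cite{Yua25}, the next statement replaces Siegel's lemma.

\begin{lemma}\label{lem:yuan}
Let $Y/\Qal$ be an irreducible projective variety of dimension $e$. Let $\ov M',\ov M''$ be nef adelic line bundles on $Y$ with $M',M''$ ample, and put $\ov M=\ov M'-\ov M''$. Assume that $h^0(Y,kM)\geq\nu k^e/e!-o(k^e)$ with $\nu>0$. Then for all large $k$ there is a non-zero section $s$ of $kM$ with
$$h(s)\leq k\,\nu^{-1}\,(\ov M')^e\cdot\ov M''+o(k).$$
\end{lemma}
\begin{proof}
By Yuan's theorem \cite[Theorem 2.2]{Yua08}, the normalized arithmetic Euler characteristic for the sup norms satisfies
$$\chi(k\ov M)\geq\frac{(\ov M')^{e+1}-(e+1)(\ov M')^e\cdot\ov M''}{(e+1)!}\,k^{e+1}-o(k^{e+1}).$$
This is stated there for ample Hermitian line bundles on a model, and it passes to uniform limits of metrics. Minkowski's theorem gives $s\neq0$ with $h(s)\leq-\chi(k\ov M)/h^0(Y,kM)+O(1)$. Since both intersection numbers are non-negative, the lemma follows.
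\end{proof}

\subsection{Diophantine approximation}
We need three known theorems. The first is Faltings's approximation theorem.

\begin{theorem}[{\cite[Theorem 2]{Fal91}}]\label{thm:approx}
Let $E$ be an effective divisor on an abelian variety $A$ over a number field $K$, let $v$ be a place of $K$ and let $\eps>0$. Then $\lambda_{E,v}(y)\leq\eps\,\hh(y)+O(1)$ for $y\in(A\setminus E)(K)$.
\end{theorem}

The second is R\'emond's form of Vojta's inequality. The set $W'$ below is the union of the positive-dimensional cosets in $W$, which is a proper closed subset by \cite{Kaw80}.

\begin{theorem}[\cite{Rem00}]\label{thm:remond}
Let $W$ be an irreducible subvariety, with trivial stabilizer, of an abelian variety over $\Qal$, and let $e=\dim W$. There are a proper closed subset $W'\subsetneq W$ and a constant $c>1$ such that no points $p_0,\dots,p_e\in(W\setminus W')(\Qal)$ satisfy
$$|p_0|\geq c,\qquad|p_{i+1}|\geq c|p_i|,\qquad\langle p_i,p_{i+1}\rangle\geq(1-c^{-1})|p_i||p_{i+1}|\qquad(0\leq i<e).$$
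\end{theorem}

\begin{corollary}\label{cor:stab}
Let $(p_n)$ be a generic sequence in an irreducible subvariety $W$ of an abelian variety $A/\Qal$. Assume that $p_n/\rho_n\to\xi$ in $A_\R$ for some real numbers $\rho_n\to\infty$. Then $W+A_\xi=W$.
\end{corollary}
\begin{proof}
Let $q$ be the quotient map by the stabilizer of $W$. The sequence $q(p_n)$ is generic in $q(W)$, which has trivial stabilizer. If $q(\xi)\neq0$, then $|q(p_n)|\to\infty$ and the directions of the $q(p_n)$ converge. This contradicts Theorem \ref{thm:remond}, so $q(\xi)=0$.
\end{proof}

The third is Faltings's product theorem. Let $F$ be a non-zero polynomial over $\Qal$ in $m$ blocks of $d$ variables, of degree at most $\delta_i$ in the $i$-th block. Its \emph{index} at a point is the minimum of $\sum_i|\beta_i|/\delta_i$ over the multi-indices $(\beta_1,\dots,\beta_m)$ of its non-zero Taylor coefficients at that point.

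\begin{theorem}[{\cite[Section 3]{Fal91}, \cite{Eve95}}]\label{thm:product}
Given $m\geq2$, $d\geq1$ and $\sigma>0$, there is an integer $c\geq1$ with the following property. Assume that $\delta_i\geq c\,\delta_{i+1}$ for $i<m$ and that $F$ has index at least $\sigma$ at $(p_1,\dots,p_m)$. Then there are an index $i$ and a non-zero polynomial $f$ in $d$ variables such that
$$f(p_i)=0,\qquad\deg f\leq c,\qquad\delta_i\,h(f)\leq c\,(h(F)+\delta_1+\dots+\delta_m).$$
\end{theorem}

The references place the point on a proper product subvariety of $(\PP^d)^m$, with bounds of this shape for the degrees and heights of the factors. One obtains $f$ from the Chow form of a proper factor.

We also need the implicit function theorem with control of the radii.

\begin{lemma}\label{lem:implicit}
Let $f\in\Qal[u_1,\dots,u_d,w]$ have degree at most $\delta$, and let $p=(u^0,w^0)$ be a zero of $f$ with $\partial_wf(p)\neq0$. Let $w(u)$ be the power series in $u-u^0$ with $w(u^0)=w^0$ and $f(u,w(u))=0$. There are $r_v\in(0,1]$, almost all equal to $1$, such that $w(u)$ converges and satisfies $|w(u)-w^0|_v\leq1$ on the open polydisc of radius $r_v$ about $u^0$, and
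$$\sum_vn_v\log(1/r_v)\ll_{d,\delta}h(f)+h(p)+1.$$
\end{lemma}
\begin{proof}
Write $f(u^0+U,w^0+W)/\partial_wf(p)=W-g(U,W)$. Each monomial of $g$ is divisible by $W^2$ or by some $U_j$. For finite $v$, let $R_v$ be the maximum of $1$ and the absolute values of the coefficients of $g$. For infinite $v$, let $R_v$ be $2\delta$ times the sum of the same numbers.

If $\rho<1/R_v$ and $\max_j|U_j|_v\leq\rho^2$, then $W\mapsto g(U,W)$ is a contraction of the disc $|W|_v\leq\rho$, uniformly in $U$. The iterates of $0$ therefore converge uniformly to the required solution. So we can take $r_v=R_v^{-2}$. The estimate holds because the affine height of the coefficients of $g$ is $\ll h(f)+h(p)+1$.
\end{proof}

\subsection{Holomorphic Morse inequalities}
Let $\vartheta$ be a smooth real $(1,1)$-form on a compact complex manifold $Y$ of dimension $e$. We denote by $I(Y,\vartheta)$ the integral of $\vartheta^e$ over the set of points where $\vartheta$ has at most one negative eigenvalue.

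\begin{theorem}[Demailly \cite{Dem85}]\label{thm:morse}
If $\vartheta$ is the Chern form of a smooth Hermitian metric on a line bundle $M$, then $h^0(Y,kM)\geq I(Y,\vartheta)\,k^e/e!-o(k^e)$.
\end{theorem}

The integrand, extended by zero to all of $Y$, is a continuous function of $\vartheta$, because the determinant vanishes where the signature changes. Hence $I(Y,\vartheta)$ varies continuously in smooth proper families.

\section{Reduction to a family of covers}\label{sec:red}

Fix a very ample symmetric line bundle $L$ on $A$. We may assume that it defines $\hh$. We first reduce Theorem \ref{thm:height} to a one-sided statement.

\begin{proposition}\label{prop:key}
Let $\pi:X\to A$ be a cover over $\Qal$ with $X$ smooth, and let $D$ be a divisor with $\pi_*D$ ample. Let $(x_n)$ be a generic sequence in $X(\Qal)$ such that the points $y_n=\pi(x_n)$ lie in a group $\Gamma$ of finite rank and $H_n=\hh(y_n)\to\infty$. Then $\liminf h_D(x_n)/H_n\geq0$.
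\end{proposition}

\begin{lemma}\label{lem:implies}
Proposition \ref{prop:key} implies Theorem \ref{thm:height}.
\end{lemma}
\begin{proof}
Pulling $D$ back to a resolution does not change $\pi_*D$, so we may assume that $X$ is smooth. Put $D_0=(\deg\pi)D-\pi^*\pi_*D$, so that $\pi_*D_0=0$. Suppose that the theorem fails. As $X$ has countably many closed subsets, there are $\eps>0$ and a generic sequence $(x_n)$ over $\Gamma$ with $|h_{D_0}(x_n)|>\eps H_n+n$.

Since $\pi^*L$ is big, $|h_{D_0}|\ll\hh\circ\pi+1$ outside a proper closed subset. Thus $H_n\to\infty$. For every $l\geq1$, the divisors $\pi^*L\pm lD_0$ have ample push-forward. The proposition gives $\limsup|h_{D_0}(x_n)|/H_n\leq1/l$, which is a contradiction for large $l$.
\end{proof}

From now until the end of Section \ref{sec:proof}, we assume that Proposition \ref{prop:key} fails. After multiplying $D$ by a positive integer and passing to a subsequence, we have $\limsup h_D(x_n)/H_n<-1$. Since $\Gamma\otimes\R$ has finite dimension, we may also assume that
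$$y_n/|y_n|\longrightarrow\xi\in A_\R .$$
Put $d=\dim A_\xi\geq1$, and let $\varphi:X\to A/A_\xi$ be the morphism induced by $\pi$. Fix a N\'eron--Tate height on $A/A_\xi$ and set $\eta_n=1+\hh(\varphi(x_n))$. As $\xi$ maps to zero in the quotient, we have $\eta_n=o(H_n)$.

Choose a very ample line bundle $N$ on $X$ such that $N'=N-D$ and $N-\pi^*L$ are very ample. The generic fiber of $\varphi$ has dimension $d$. So there is a basis $z_0,\dots,z_r$ of $H^0(X,N)$ such that $z_0,\dots,z_d$ have no common zero on it. These sections define a finite morphism from the generic fiber onto $\PP^d$. Put
$$u=(z_1/z_0,\dots,z_d/z_0),\qquad w_l=z_l/z_0\quad(d<l\leq r).$$
Each $w_l$ is integral over $\Qal(A/A_\xi)[u]$. Let $f_l\in\Qal(A/A_\xi)[u,w]$ be its minimal polynomial, which is monic in $w$. The rational function $\partial_wf_l(u,w_l)$ on $X$ is non-zero.

Let $T_0\subseteq A/A_\xi$ be a dense open set over which $\varphi$ is smooth, the sections $z_0,\dots,z_d$ have no common zero, and the coefficients of the $f_l$ are regular. Let $\varphi^{-1}(T_0)\to T\to T_0$ be the Stein factorization. Then $T$ is smooth and irreducible, and the fibers $Y_t$, for $t\in T$, form a smooth family of irreducible projective varieties of dimension $d$. If $A_\xi=A$, then $T$ is a point and the only fiber is $X$.

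Give $N$ the standard metric defined by $z_0,\dots,z_r$, give $N'$ the standard metric defined by some basis of sections, and put $\ov D=\ov N-\ov N'$. We discard finitely many terms of the sequence. Then, for all $n$, we have $\varphi(x_n)\in T_0$, neither $z_0$ nor any $\partial_wf_l(u,w_l)$ vanishes at $x_n$, and
\begin{equation}\label{eq:heights}
h_{\ov D}(x_n)\leq-H_n,\qquad h_{\ov N}(x_n)\ll H_n,\qquad1\leq\eta_n\leq H_n .
\end{equation}
The middle inequality uses that $\pi^*L$ is big.

Let $Y_n$ be the fiber $Y_t$ through $x_n$, and let $f_{l,n}\in\Qal[u,w]$ be the specialization of $f_l$ at $\varphi(x_n)$. It is monic in $w$, has bounded degree, and satisfies
\begin{equation}\label{eq:fln}
f_{l,n}(u,w_l)=0\text{ on }Y_n,\qquad h(f_{l,n})\ll\eta_n .
\end{equation}
The map $(z_0:\dots:z_d):Y_n\to\PP^d$ is finite and surjective. Since $\partial_wf_{l,n}$ does not vanish at $x_n$, the functions $u-u(x_n)$ are local coordinates on $Y_n$ at $x_n$.

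The next lemma says that $x_n$ lies on no hypersurface of $Y_n$ of bounded degree and small height. For related uses of Vojta's inequality with perturbed points or varying subvarieties, see \cite{Rem03,Dil20}.

\begin{lemma}\label{lem:free}
For every integer $c\geq1$ there are $\eps_0>0$ and $n_0$ such that, for $n\geq n_0$, no non-zero polynomial of degree at most $c$ and height at most $\eps_0H_n$ vanishes at $u(x_n)$.
\end{lemma}
\begin{proof}
Otherwise, along a subsequence, there are non-zero forms $g_n(z_0,\dots,z_d)$ of degree $c$ which vanish at $x_n$ and satisfy $h(g_n)=o(H_n)$. Choose an abelian variety $A'$ with a finite surjective morphism $\psi$ to the projective space of such forms. Choose $y_n'\in A'(\Qal)$ with $\psi(y'_n)=[g_n]$. Then $\hh(y'_n)=o(H_n)$, so $(y_n,y'_n)/|y_n|\to(\xi,0)$.

After passing to a subsequence, $(x_n,y'_n)$ is generic in an irreducible closed subvariety $W\subseteq X\times A'$. Since $W$ dominates $X$, its image in $A\times A'$ has dimension $\dim W$. By Corollary \ref{cor:stab}, this image is stable under $A_\xi\times0$. Hence the image of $W$ in $(A/A_\xi)\times A'$ has dimension $\dim W-d$, and all components of the fibers of $W\to(A/A_\xi)\times A'$ have dimension at least $d$.

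A component through $(x_n,y'_n)$ lies in $Y_n\times\{y'_n\}$, so it is equal to it. Now the form $\psi(y')$ vanishes at $x$ for every $(x,y')\in W$, as this is a closed condition. Therefore $g_n$ vanishes on $Y_n$. This is impossible, since $Y_n$ maps onto $\PP^d$.
\end{proof}

\section{The main estimate}\label{sec:est}

Let $m\geq2$ and $\omega\geq1$ be integers, let $b=(b_1,\dots,b_m)$ be a tuple of positive integers, and put $a_i=b_i^2$. Write $p_i:X^m\to X$ for the projections and $\pi_i=\pi\circ p_i$. For a line bundle $J$ on $X$, put $J_a=\sum_ia_ip_i^*J$. We consider the line bundles
$$P^\pm=\sum_{i<j}(b_i\pi_i\pm b_j\pi_j)^*L,\qquad M=\omega P^-+D_a$$
on $X^m$. For $\mathbf t\in T(\C)^m$, write $Y_{\mathbf t}=Y_{t_1}\times\dots\times Y_{t_m}$.

\begin{proposition}\label{prop:volume}
There are $m\geq2$, $\omega\geq1$ and $\nu>0$ such that, for all $b$ and all $\mathbf t\in T(\C)^m$,
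$$h^0(Y_{\mathbf t},kM)\geq\nu\,(a_1\cdots a_m)^d\,\frac{k^{md}}{(md)!}-o(k^{md})\qquad(k\to\infty).$$
The error term may depend on $b$.
\end{proposition}

Let $\alpha$ be the translation-invariant K\"ahler form representing $c_1(L)$. Let $\theta$ be the Chern form of a smooth Hermitian metric on $\mathcal{O}(D)$. Then $M$ has the Chern form
$$\vartheta_b=\omega\sum_{i<j}(b_i\pi_i-b_j\pi_j)^*\alpha+\sum_ib_i^2\,p_i^*\theta .$$

Since $T$ is connected, all the $Y_t$ are homologous in $X$. The preimage of a general coset of $A_\xi$ consists of $\deg(T/T_0)$ of them. By the projection formula, $\int_{Y_t}\pi^*\alpha^d>0$, and
\begin{equation}\label{eq:projection}
\deg(T/T_0)\int_{Y_t}\theta\wedge\pi^*\gamma=\int_{A_\xi}c_1(\pi_*D)\wedge\gamma
\end{equation}
for every invariant $(d-1,d-1)$-form $\gamma$ on $A$. In particular, $\pi$ maps $Y_t$ onto a coset of $A_\xi$, and this map is \'etale on a dense open set $U_t\subseteq Y_t$.

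At $y\in U_t$ we use $d\pi$ to identify the tangent space of $Y_t$ with $V=\mathrm{Lie}(A_\xi)$. Then $\theta$ gives a real $(1,1)$-form $\theta_y$ on $V$. For any such form $\Sigma$ on $V$, put $\det\Sigma=\Sigma^d/\alpha^d$. Let $\det_1\Sigma$ be $\det\Sigma$ if $\Sigma$ has at most one negative eigenvalue, and $0$ otherwise. The function $\det_1$ is continuous.

Fix $t_0\in T(\C)$ and put $U=U_{t_0}$. Let $\mu$ be the probability measure on $U$ proportional to $\pi^*\alpha^d$. For $(y_1,\dots,y_m)\in U^m$, put $\Sigma_m=(\theta_{y_1}+\dots+\theta_{y_m})/m$.

\begin{lemma}\label{lem:lln}
For all large $m$, we have $\int_{U^m}\det_1(\Sigma_m)\,d\mu^m>0$.
\end{lemma}
\begin{proof}
The function $y\mapsto\theta_y$ may be unbounded near the ramification locus. However, for $1\leq j\leq d$ the coefficients of $\theta_y^j$ are $\mu$-integrable. Indeed, each of them, multiplied by $\pi^*\alpha^d$, equals $\theta^j\wedge\pi^*\gamma$ for an invariant form $\gamma$, and this is a smooth form on the compact manifold $Y_{t_0}$.

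In particular the mean $\ov\theta=\int_U\theta_y\,d\mu$ exists. By \eqref{eq:projection}, it is a positive multiple of the invariant form representing $c_1(\pi_*D)|_{A_\xi}$. Thus $\ov\theta$ is positive definite. By the weak law of large numbers, $\Sigma_m\to\ov\theta$ in probability. Hence $\det_1\Sigma_m\to\det\ov\theta>0$ in probability.

To pass to the integrals, it suffices to show that the functions $\det\Sigma_m$ are uniformly integrable. We have
$$\det\Sigma_m=m^{-d}\sum_{1\leq i_1,\dots,i_d\leq m}\frac{\theta_{y_{i_1}}\wedge\dots\wedge\theta_{y_{i_d}}}{\alpha^d}.$$
Group the equal indices in a summand. The summand becomes a linear combination of products of coefficients of powers $\theta_{y_i}^{j}$, where the factors of each product involve distinct variables $y_i$. So it is integrable. Its distribution depends only on which of $i_1,\dots,i_d$ coincide. Thus the summands, for all $m$, have finitely many distributions, and they form a uniformly integrable family. The same is then true of their averages.
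\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:volume}]
Fix $m\geq2$ as in Lemma \ref{lem:lln}. We first take $b=\mathbf1=(1,\dots,1)$ and work on $Y_{t_0}^m$. Write $\vartheta_{\mathbf1}=\omega Q+\theta'$, where $\theta'=\sum_ip_i^*\theta$. At a point of $U^m$, the form $Q$ is a fixed semipositive form on $V^m$ whose kernel is the diagonal. The restriction of $\theta'$ to the diagonal is $m\Sigma_m$.

It follows that $Q^j=0$ on $Y_{t_0}^m$ for $j>(m-1)d$. So the forms $\omega^{-(m-1)d}\,\vartheta_{\mathbf1}^{md}$ are uniformly bounded on $Y_{t_0}^m$ for $\omega\geq1$. As $\omega\to\infty$ they converge on $U^m$ to
$$\binom{md}{d}Q^{(m-1)d}\wedge\theta'^{\,d}=c\,\det(\Sigma_m)\,d\mu^m,$$
where $c>0$ is a constant.

At a point where $\Sigma_m$ is non-degenerate, $V^m$ is the direct sum of the diagonal and its $\theta'$-orthogonal complement. This decomposition is also orthogonal for $Q$, and $Q$ is positive definite on the complement. Thus, for large $\omega$, the forms $\vartheta_{\mathbf1}$ and $\Sigma_m$ have the same number of negative eigenvalues at this point. At the other points the limit above is zero. By dominated convergence,
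$$\lim_{\omega\to\infty}\omega^{-(m-1)d}\,I(Y_{t_0}^m,\vartheta_{\mathbf1})=c\int_{U^m}{\det}_1(\Sigma_m)\,d\mu^m>0 .$$
Fix $\omega$ with $I(Y_{t_0}^m,\vartheta_{\mathbf1})>0$. By continuity, there is $\nu>0$ such that $I(Y_{\mathbf t},\vartheta_{\mathbf1})\geq\nu$ for all $\mathbf t$ in a non-empty Euclidean open set $\mathcal{U}\subseteq T(\C)^m$.

Now let $b$ be arbitrary. At each point of $U_{t_1}\times\dots\times U_{t_m}$, the form $\vartheta_b$ is the pull-back of $\vartheta_{\mathbf1}$ under the linear automorphism $\mathrm{diag}(b_1,\dots,b_m)$ of $V^m$. The two forms therefore have the same signature, and $\vartheta_b^{md}=(a_1\cdots a_m)^d\,\vartheta_{\mathbf1}^{md}$. Hence
$$I(Y_{\mathbf t},\vartheta_b)=(a_1\cdots a_m)^d\,I(Y_{\mathbf t},\vartheta_{\mathbf1}),$$
and Theorem \ref{thm:morse} proves the estimate for $\mathbf t\in\mathcal{U}$.

Finally, by semicontinuity, for each $k$ the function $\mathbf t\mapsto h^0(Y_{\mathbf t},kM)$ attains its minimum outside a proper Zariski closed subset of $T^m$. These countably many subsets do not cover $\mathcal{U}$. So some point of $\mathcal{U}$ attains the minimum for every $k$, and the estimate holds for all $\mathbf t$.
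\end{proof}

\section{A height inequality}\label{sec:ineq}

Fix $m,\omega,\nu$ as in Proposition \ref{prop:volume}, and put $\kappa=2\omega(m-1)+1$. Choose a tuple $b$ and indices $n_1,\dots,n_m$. From now on we abbreviate $x_{n_i},y_{n_i},Y_{n_i},H_{n_i},\eta_{n_i}$ to $x_i,y_i,Y_i,H_i,\eta_i$. We put
$$x=(x_1,\dots,x_m),\qquad Y=Y_1\times\dots\times Y_m,\qquad|a|=a_1+\dots+a_m .$$
Implied constants do not depend on $b$, on the indices $n_i$, or on the integer $k$ and the section $s$ below.

The canonical metric on $L$ and the metric of $\ov D$ define $\ov P^\pm$ and $\ov M$. By \eqref{eq:cube},
\begin{equation}\label{eq:Ppm}
\ov P^++\ov P^-\cong2(m-1)(\pi^*\ov L)_a .
\end{equation}
Therefore
$$\ov E:=\kappa\ov N_a-\ov M\cong\omega\ov P^++(\kappa-1)(\ov N-\pi^*\ov L)_a+\ov N'_a .$$
Fix bases of sections of the very ample bundles $L$, $N-\pi^*L$ and $N'$. Taking all products of their pull-backs, we get finitely many sections $e_j$ which generate $E$ and satisfy
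\begin{equation}\label{eq:ej}
\Big|\log\max_j\|e_j\|_v\Big|\leq c_v|a|
\end{equation}
at every $v$-adic point of $X^m$. Here $c_v\geq0$ and $\sum_vn_vc_v\ll1$.

Let $s$ be a non-zero section of $kM$ on $Y$. Trivialize $M$ near $x$ and expand $s$ in the local coordinates $u-u(x_i)$ of the factors. Let $\ind(s)$ be the minimum of $\sum_i|\beta_i|/a_i$ over the multi-indices $\beta=(\beta_1,\dots,\beta_m)$ of the non-zero coefficients. It does not depend on the trivialization.

The quotients
$$g_j=s\,e_j^k\Big/\prod_i(p_i^*z_0)^{k\kappa a_i}$$
are regular functions on the affine open set $Y^0\subseteq Y$ where no $p_i^*z_0$ vanishes. For a $v$-adic point $x'=(x'_1,\dots,x'_m)$ of $Y^0$, put $|x'_i|_v=\max_l|(z_l/z_0)(x'_i)|_v\geq1$. By \eqref{eq:ej},
\begin{equation}\label{eq:gj}
\log|g_j(x')|_v\leq\log\sup\|s\|_v+kc_v|a|+k\kappa\sum_ia_i\log|x'_i|_v .
\end{equation}

\begin{proposition}\label{prop:index}
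We have
$$-k\,h_{\ov M}(x)\leq h(s)+O\Big(k|a|+\ind(s)\max_ia_iH_i\Big).$$
\end{proposition}
\begin{proof}
Let $\beta$ be a multi-index which realizes $\ind(s)$, and let $\gamma_j$ be the Taylor coefficient of $g_j$ at $x$ with multi-index $\beta$. By the minimality of $\beta$, the vector $(\gamma_j)_j$ is a non-zero multiple of $(e_j(x)^k)_j$. So the product formula and \eqref{eq:ej} give
\begin{equation}\label{eq:lower}
\sum_vn_v\log\max_j|\gamma_j|_v=k\,h_{\ov E}(x)+O(k|a|).
\end{equation}

Apply Lemma \ref{lem:implicit} to the polynomials $f_{l,n_i}$ at $x_i$, and let $r_{i,v}$ be the smallest of the resulting radii. By \eqref{eq:heights} and \eqref{eq:fln}, we have $\sum_vn_v\log(1/r_{i,v})\ll H_i$. The expansions of the $w_l$ define an analytic map from the product of the polydiscs of radii $r_{i,v}$ to $Y^0$. On its image $|x'_i|_v\leq|x_i|_v$ if $v$ is finite, and $|x'_i|_v\leq2|x_i|_v$ if $v$ is infinite.

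We bound $g_j$ there by \eqref{eq:gj}, apply Cauchy's inequality and sum over $v$. This shows that the left side of \eqref{eq:lower} is at most
$$h(s)+k\kappa\sum_ia_ih_{\ov N}(x_i)+O\Big(k|a|+\sum_i|\beta_i|H_i\Big).$$
To conclude, note that $h_{\ov E}(x)=\kappa\sum_ia_ih_{\ov N}(x_i)-h_{\ov M}(x)$ and $\sum_i|\beta_i|H_i\leq\ind(s)\max_ia_iH_i$.
\end{proof}

\section{Arithmetic bounds}\label{sec:arith}

We now construct a section of small height and turn it into a polynomial.

\begin{lemma}\label{lem:small}
There are $k\geq1$ and a non-zero section $s$ of $kM$ on $Y$ with $h(s)\ll k\sum_ia_i\eta_i$.
\end{lemma}
\begin{proof}
Write $\ov M=\ov M'-\ov M''$, where $\ov M'=\omega\ov P^-+\ov N_a$ and $\ov M''=\ov N'_a$. Both are nef, with ample underlying bundles. Put $\ov R=\pi^*\ov L+\ov N+\ov N'$. By \eqref{eq:Ppm}, the differences $\kappa\ov R_a-\ov M'$ and $\kappa\ov R_a-\ov M''$ are nef. Using the formula for the height of a product \cite[Section 2.3]{BGS94}, we get
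\begin{align*}
(\ov M')^{md}\cdot\ov M''\cdot Y&\leq\kappa^{md+1}\,\ov R_a^{\,md+1}\cdot Y\\
&\ll(a_1\cdots a_m)^d\sum_ia_i\,(\ov R^{d+1}\cdot Y_i)\prod_{j\neq i}(R^d\cdot Y_j).
\end{align*}

The degrees $R^d\cdot Y_j$ are constant. Since $\ov R$ is nef, the height $\ov R^{d+1}\cdot Y_i$ is at most the height of the whole fiber $\varphi^{-1}(\varphi(x_i))$. Up to $O(1)$, this is the height of the Chow form of the fiber in the embedding given by $R$ \cite[Section 4.3]{BGS94}. The Chow form of $\varphi^{-1}(\tau)$ is given by a morphism from $T_0$ to a projective space. Hence $\ov R^{d+1}\cdot Y_i\ll\eta_i$.

We now apply Lemma \ref{lem:yuan} with the lower bound of Proposition \ref{prop:volume}. The factor $(a_1\cdots a_m)^d$ cancels, and the term $o(k)$ is at most $k$ for large $k$.
\end{proof}

Let $\delta=\prod_i(N^d\cdot Y_i)$ be the degree of the finite map $Y\to(\PP^d)^m$. It does not depend on the indices $n_i$. Put $\delta_i=\delta\kappa ka_i$.

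\begin{lemma}\label{lem:poly}
Let $s$ be as in Lemma \ref{lem:small}. There is a non-zero polynomial $F$ in $m$ blocks of $d$ variables, of degree at most $\delta_i$ in the $i$-th block, such that $h(F)\ll k\sum_ia_i\eta_i$ and the index of $F$ at $(u(x_1),\dots,u(x_m))$ is at least $\ind(s)/(\delta\kappa k)$.
\end{lemma}
\begin{proof}
Choose $j$ with $e_j(x)\neq0$, so that $g_j\neq0$. Let $F$ be the norm of $g_j$ under $Y\to(\PP^d)^m$. The norm of the section $se_j^k$ of $k\kappa N_a$ is a section of $\mathcal{O}(\delta_1,\dots,\delta_m)$. This shows that $F$ is a polynomial with the stated degrees.

The rational function $F/g_j$ on $Y$ is a product of conjugates of $g_j$, so it is integral over the polynomial ring. As $Y$ is smooth, it is regular at $x$. Hence $F$ is a multiple of $s$ near $x$, which gives the bound for the index.

At each place $v$, the coefficients of $F$ are bounded by the supremum of $|F|_v$ on the closed unit polydisc. A value of $F$ there is a product of $\delta$ values of $g_j$ at points $x'$ lying over this polydisc. The coordinates $w_l(x'_i)$ are roots of the monic equations \eqref{eq:fln}. So $\log|x'_i|_v\leq c_{i,v}$, for constants with $\sum_vn_vc_{i,v}\ll\eta_i$. By \eqref{eq:gj},
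$$h(F)\leq\delta\,h(s)+O\Big(k|a|+k\sum_ia_i\eta_i\Big)\ll k\sum_ia_i\eta_i.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{thm:height}}\label{sec:proof}

By Lemma \ref{lem:implies}, it remains to derive a contradiction from the assumptions of Section \ref{sec:red}. Let $0<\eps\leq1/2$. The implied constants below do not depend on $\eps$. We can choose arbitrarily large indices $n_1<\dots<n_m$ such that
$$\big|\,y_i/|y_i|-\xi\,\big|\leq\eps,\qquad\eta_i\leq\eps H_i\qquad(i\leq m),\qquad\qquad|y_i|\leq\eps|y_{i+1}|\qquad(i<m).$$
Put $b_i=\lfloor|y_m|/|y_i|\rfloor$ and $H=H_m$. Then $(1-\eps)|y_m|\leq b_i|y_i|\leq|y_m|$, and therefore
\begin{equation}\label{eq:choice}
\frac H4\leq a_iH_i\leq H,\qquad|a|\leq\sum_ia_i\eta_i\leq m\eps H,\qquad\frac{a_i}{a_{i+1}}\geq\frac1{4\eps^2}.
\end{equation}
Moreover, each $b_iy_i$ is within $2\eps|y_m|$ of $|y_m|\xi$. By \eqref{eq:heights}, for small $\eps$ we get
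$$h_{\ov M}(x)=\omega\sum_{i<j}|b_iy_i-b_jy_j|^2+\sum_ia_ih_{\ov D}(x_i)\leq8\omega m^2\eps^2H-\frac{mH}4\leq-\frac H4 .$$

Let $s$ be given by Lemma \ref{lem:small}. Proposition \ref{prop:index} and \eqref{eq:choice} yield
$$kH\ll\eps kH+\ind(s)H .$$
Thus $\ind(s)\gg k$ for small $\eps$. So the polynomial $F$ of Lemma \ref{lem:poly} has index at least $\sigma$, for some $\sigma>0$ independent of $\eps$ and of the $n_i$. We also have $h(F)+\sum_i\delta_i\ll\eps kH$.

Let $c$ be the constant of Theorem \ref{thm:product} for $m,d,\sigma$, and let $\eps_0,n_0$ be given by Lemma \ref{lem:free} for this $c$. For small $\eps$ we have $\delta_i\geq c\,\delta_{i+1}$ by \eqref{eq:choice}. Theorem \ref{thm:product} then gives an index $i$ and a non-zero polynomial $f$ of degree at most $c$ which vanishes at $u(x_i)$ and satisfies
$$h(f)\ll\frac{\eps kH}{\delta_i}\ll\frac{\eps H}{a_i}\leq4\eps H_i .$$
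If $\eps$ is small enough and $n_1\geq n_0$, this contradicts Lemma \ref{lem:free}. Proposition \ref{prop:key} and Theorem \ref{thm:height} are proved.\qed

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:ML}}\label{sec:appl}

\subsection{Integral points}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal{R}$ be an $S$-integral set. We apply Theorem \ref{thm:height} with $D=B$ and $\Gamma=A(K)$. Since $\pi_*B$ is ample, there are $c>0$ and a proper closed subset $Z\subsetneq X$ such that
$$h_B(x)\geq c\,\hh(\pi(x))-O(1)\qquad\text{for }x\in X(K)\setminus Z .$$
Choose an effective divisor $E$ on $A$ such that $\pi^*E-B$ is effective. A large multiple of any effective divisor containing $\pi(B)$ will do. For $x\in\mathcal{R}\setminus\pi^{-1}(E)$, integrality and Theorem \ref{thm:approx} give
$$h_B(x)\leq\sum_{v\in S}n_v\lambda_{B,v}(x)+O(1)\leq\sum_{v\in S}n_v\lambda_{E,v}(\pi(x))+O(1)\leq\frac c2\,\hh(\pi(x))+O(1).$$
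So $\hh\circ\pi$ is bounded on $\mathcal{R}\setminus(Z\cup\pi^{-1}(E))$. By Northcott's theorem this set lies in finitely many fibers of $\pi$. Hence $\mathcal{R}$ is not Zariski dense.

Suppose now that $A$ is geometrically simple, $\pi$ is finite and $B\neq0$. Then $\pi_*B$ is effective and non-zero, hence ample. By the first part, $\pi(\mathcal{R})$ lies in a proper closed subset of $A$. Such a subset has finitely many rational points \cite[Theorem 1]{Fal91}, so $\mathcal{R}$ is finite.
\end{proof}

\subsection{Additive extensions}
An extension $0\to\Ga\to G\xrightarrow{p}A\to0$ is the complement of a section $G_\infty$ in a $\PP^1$-bundle $p:\ov G\to A$. For a subvariety $V\subseteq G$, we write $\ov V$ for its closure in $\ov G$.

\begin{lemma}\label{lem:boundary}
If the first assertion of Theorem \ref{thm:ML} fails over $\Omega$, then there are an extension $G$ as above with $\dim A>0$, a finitely generated group $\Gamma\subseteq G(\Omega)$ and a prime divisor $V\subset G$ dominating $A$, such that $V\cap\Gamma$ is Zariski dense in $V$ and $\Delta=p(\ov V\cap G_\infty)$ is an ample divisor on $A$.
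\end{lemma}
\begin{proof}
Start from a counterexample and take the Zariski closure of $V\cap\Gamma$. If all its components were cosets of algebraic subgroups, then $V\cap\Gamma$ would be a finite union of cosets. So we may assume that $V$ is irreducible and not a coset, and that $V\cap\Gamma$ is dense in $V$.

A quotient of $G$ is an abelian variety or an extension of one by $\Ga$. Dividing by the stabilizer, we may assume that $V$ has trivial stabilizer and positive dimension. After a translation, $0\in V$. By Faltings's theorem \cite{Fal94}, the closure of $p(V)$ is an abelian subvariety. Replace $A$ by this subvariety, $G$ by its preimage, and $\Gamma$ by its intersection with that preimage. Then $V$ dominates $A$. Since $V\neq G$, the group $G$ is an extension by $\Ga$ and $V$ is a divisor. Thus $\dim A=\dim V>0$.

As $G_\infty$ is a section, $\Delta$ is an effective divisor on $A$, possibly zero. Suppose that it is not ample. Then it is stable under an abelian subvariety $A_1\neq0$ \cite[Section 6]{Mum70}. Let $G_1$ be the largest abelian subvariety of $p^{-1}(A_1)$. It meets $\Ga$ trivially, so $\dim G_1\leq\dim A_1$.

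Let $x\in V$ with $p(x)\notin\Delta$. The coset $p(x)+A_1$ misses $\Delta$, so $V\cap(x+p^{-1}(A_1))$ is complete. Since $V$ is a divisor, a component $W$ of this intersection through $x$ has dimension at least $\dim A_1$. The complete irreducible variety $W-x$ contains $0$, so it generates an abelian variety, and $W\subseteq x+G_1$. Comparing dimensions, we find $W=x+G_1$ and $G_1\neq0$. As this holds for a dense set of $x\in V$, the group $G_1$ stabilizes $V$. This is a contradiction.
\end{proof}

To pass from $\Qal$ to $\Omega$ we use two specialization theorems of Masser \cite{Mas89,Mas96}, in the following combined form. Let $\mathcal{A}$ be an abelian scheme over an irreducible variety $\mathcal{S}/\Qal$, such that all endomorphisms of its geometric generic fiber are defined over $\mathcal{S}$. Let $\Lambda\subseteq\mathcal{A}(\mathcal{S})$ be a finitely generated group. Then there is $\tau\in\mathcal{S}(\Qal)$ such that $\Lambda\to\mathcal{A}_\tau(\Qal)$ is injective and $\en(\mathcal{A})\to\en(\mathcal{A}_\tau)$ is bijective. The two conditions can be met together because, among the points of a fixed large degree bound and of height at most $h$, each exceptional set lies on a hypersurface of degree polynomial in $h$, while a hypersurface containing all these points has degree exponential in $h$.

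\begin{proof}[Proof of Theorem \ref{thm:ML}]
Suppose that the first assertion fails, and take $G,\Gamma,V$ as in Lemma \ref{lem:boundary}.

Assume first that $\Omega=\Qal$. For suitable $K$ and $S$, the variety $V$ is defined over $K$, the group $G$ extends to a group scheme of finite type over $\mathcal{O}_{K,S}$, and the generators of $\Gamma$ extend to sections. Then all elements of $\Gamma$ extend. So $V\cap\Gamma$ is $S$-integral on the cover $X=\ov V$ of $A$, with respect to $B=G_\infty|_X$. The effective divisor $p_*B$ has support $\Delta$, hence is ample. This contradicts Theorem \ref{thm:main}, and proves the first assertion over $\Qal$.

In general, spread out $G$, $\ov G$, $\ov V$, $\Gamma$ and the endomorphisms of $A$ over $\mathcal{S}=\mathrm{Spec}\,R$, for a finitely generated $\Qal$-algebra $R\subseteq\Omega$. After shrinking $\mathcal{S}$, each fiber $\ov V_\tau$ is an irreducible divisor which meets the section at infinity and is different from it. Thus $V_\tau$ is irreducible of dimension $\dim A$ and is not complete. Choose $\tau$ by Masser's theorems, with $\Lambda=\en(A)\cdot p(\Gamma)$.

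By the case already proved, the Zariski closure of $V_\tau\cap\Gamma_\tau$ is a finite union of cosets of connected algebraic subgroups. None of them dominates $A_\tau$. Indeed, such a coset would equal $V_\tau$ by dimension, and it would be finite over $A_\tau$, hence complete.

Every proper abelian subvariety of $A_\tau$ is killed by a non-zero endomorphism, and every endomorphism lifts to $A$. So $V\cap\Gamma$ is a finite union of subsets, on each of which $\gamma\mapsto f(p(\gamma))_\tau$ is constant for some non-zero $f\in\en(A)$. By injectivity on $\Lambda$, the map $\gamma\mapsto f(p(\gamma))$ is itself constant on that subset. Therefore $p(V\cap\Gamma)$ is not Zariski dense in $A$. This is impossible, since $V\cap\Gamma$ is dense in $V$ and $V$ dominates $A$.

For the second assertion, write the maximal connected affine subgroup as $\Ga^i\times\Gm^j$. The case $i=0$ is the theorem for semiabelian varieties \cite{Voj96,McQ95}, and we have just treated $(i,j)=(1,0)$. In all other cases the group contains $\Ga^2$ or $\Ga\times\Gm$, and the examples in the introduction apply.
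\end{proof}

\begin{thebibliography}{CDJLZ22}
\bibitem[BG06]{BG06} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.
\bibitem[BGS94]{BGS94} J.-B. Bost, H. Gillet and C. Soul\'e, Heights of projective varieties and positive Green forms, \emph{J. Amer. Math. Soc.} 7 (1994).
\bibitem[Bom90]{Bom90} E. Bombieri, The Mordell conjecture revisited, \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1990).
\bibitem[CDJLZ22]{CDJLZ22} P. Corvaja, J. Demeio, A. Javanpeykar, D. Lombardo and U. Zannier, On the distribution of rational points on ramified covers of abelian varieties, \emph{Compos. Math.} 158 (2022).
\bibitem[CDY22]{CDY22} B. Cadorel, Y. Deng and K. Yamanoi, Hyperbolicity and fundamental groups of complex quasi-projective varieties, preprint, 2022.
\bibitem[CZ04]{CZ04} P. Corvaja and U. Zannier, On integral points on surfaces, \emph{Ann. of Math.} 160 (2004).
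\bibitem[Dem85]{Dem85} J.-P. Demailly, Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie, \emph{Ann. Inst. Fourier} 35 (1985).
\bibitem[Dem11]{Dem11} J.-P. Demailly, Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture, \emph{Pure Appl. Math. Q.} 7 (2011).
\bibitem[Dil20]{Dil20} G. A. Dill, Unlikely intersections with isogeny orbits in a product of elliptic schemes, \emph{Math. Ann.} 377 (2020).
\bibitem[DO26]{DO26} G. A. Dill and N. Ottolini, On the Zilber--Pink conjecture for complex semiabelian varieties, arXiv:2612.22379.
\bibitem[Eve95]{Eve95} J.-H. Evertse, An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma, \emph{Acta Arith.} 73 (1995).
\bibitem[Fal91]{Fal91} G. Faltings, Diophantine approximation on abelian varieties, \emph{Ann. of Math.} 133 (1991).
\bibitem[Fal94]{Fal94} G. Faltings, The general case of S. Lang's conjecture, in \emph{Barsotti Symposium in Algebraic Geometry}, Academic Press, 1994.
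\bibitem[FW94]{FW94} G. Faltings and G. W\"ustholz, Diophantine approximations on projective spaces, \emph{Invent. Math.} 116 (1994).
\bibitem[GHSZ19]{GHSZ19} D. Ghioca, F. Hu, T. Scanlon and U. Zannier, A variant of the Mordell--Lang conjecture, \emph{Math. Res. Lett.} 26 (2019).
\bibitem[Kaw80]{Kaw80} Y. Kawamata, On Bloch's conjecture, \emph{Invent. Math.} 57 (1980).
\bibitem[Kaw81]{Kaw81} Y. Kawamata, Characterization of abelian varieties, \emph{Compositio Math.} 43 (1981).
\bibitem[Lev09]{Lev09} A. Levin, Generalizations of Siegel's and Picard's theorems, \emph{Ann. of Math.} 170 (2009).
\bibitem[Mas89]{Mas89} D. Masser, Specializations of finitely generated subgroups of abelian varieties, \emph{Trans. Amer. Math. Soc.} 311 (1989).
\bibitem[Mas96]{Mas96} D. Masser, Specializations of endomorphism rings of abelian varieties, \emph{Bull. Soc. Math. France} 124 (1996).
\bibitem[McQ95]{McQ95} M. McQuillan, Division points on semi-abelian varieties, \emph{Invent. Math.} 120 (1995).
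\bibitem[Mum70]{Mum70} D. Mumford, \emph{Abelian Varieties}, Oxford University Press, 1970.
\bibitem[NWY07]{NWY07} J. Noguchi, J. Winkelmann and K. Yamanoi, Degeneracy of holomorphic curves into algebraic varieties, \emph{J. Math. Pures Appl.} 88 (2007).
\bibitem[R\'em00]{Rem00} G. R\'emond, In\'egalit\'e de Vojta en dimension sup\'erieure, \emph{Ann. Scuola Norm. Sup. Pisa} 29 (2000).
\bibitem[R\'em03]{Rem03} G. R\'emond, Approximation diophantienne sur les vari\'et\'es semi-ab\'eliennes, \emph{Ann. Sci. \'Ecole Norm. Sup.} 36 (2003).
\bibitem[RV20]{RV20} M. Ru and P. Vojta, A birational Nevanlinna constant and its consequences, \emph{Amer. J. Math.} 142 (2020).
\bibitem[Sil05]{Sil05} J. H. Silverman, Generalized greatest common divisors, divisibility sequences, and Vojta's conjecture for blowups, \emph{Monatsh. Math.} 145 (2005).
\bibitem[Voj91]{Voj91} P. Vojta, Siegel's theorem in the compact case, \emph{Ann. of Math.} 133 (1991).
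\bibitem[Voj96]{Voj96} P. Vojta, Integral points on subvarieties of semiabelian varieties, I, \emph{Invent. Math.} 126 (1996).
\bibitem[Voj99]{Voj99} P. Vojta, Integral points on subvarieties of semiabelian varieties, II, \emph{Amer. J. Math.} 121 (1999).
\bibitem[XY23]{XY23} J. Xie and X. Yuan, The geometric Bombieri--Lang conjecture for ramified covers of abelian varieties, preprint, 2023.
\bibitem[Yua08]{Yua08} X. Yuan, Big line bundles over arithmetic varieties, \emph{Invent. Math.} 173 (2008).
\bibitem[Yua25]{Yua25} X. Yuan, On Vojta's proof of the Mordell conjecture, preprint, 2025.
\bibitem[Zha95]{Zha95} S. Zhang, Small points and adelic metrics, \emph{J. Algebraic Geom.} 4 (1995).
\end{thebibliography}

\end{document}
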